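# Absolutely continuous spectrum and the Bethe–Sommerfeld property for limit-periodic Schrödinger operators in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karpeshina and Lee proved that a two-dimensional limit-periodic Schrödinger operator with super-exponentially convergent periodic approximations has an absolutely continuous branch of spectrum covering a half-line. We extend their theorem to every dimension $d\ge2$, under weaker hypotheses, and prove that the *entire* spectrum is purely absolutely continuous. We also show that a *polynomial* rate of approximation already produces absolutely continuous spectrum.

## 1. Results

Let $d\ge2$, let $\Gamma\subset\mathbb R^d$ be a lattice, and let $1=p_0<p_1<\cdots$ be integers with $p_n\mid p_{n+1}$. For real $V\in L^\infty(\mathbb R^d)$ put $H=-\Delta+V$ and
$$\varepsilon_n=\inf\{\|V-W\|_\infty:\ W\text{ is }p_n\Gamma\text{-periodic}\}.$$
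We consider the conditions
$$(\mathrm P_A)\quad \varepsilon_n\le Cp_{n+1}^{-A},\qquad\qquad(\mathrm E_A)\quad \varepsilon_n\le C\exp(-p_{n+1}^A).$$
We write $V\in C_b^\infty$ if all derivatives of $V$ are bounded.

### Previous results

Karpeshina and Lee [KL] treat $d=2$, rectangular $\Gamma$ and $p_n=2^n$. Their potentials are sums of trigonometric polynomials with frequencies in a fixed ball. They belong to $C_b^\infty$ and satisfy $(\mathrm E_A)$, and the proof takes $A>3\cdot10^4$. The main theorem gives a half-line in the spectrum, almost plane waves for most large momenta, nearly circular isoenergetic sets, and absolute continuity of the corresponding branch. It does not exclude singular spectrum at any energy. Time-averaged ballistic lower bounds for suitable states were added in [KLSS].

The closest other results I know are the following.

- Skriganov and Sobolev [SS] obtain a half-line for $2\le d\le4$ when $V$ is periodic in one direction.
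- Krüger [Kr] proves pure absolute continuity for *discrete* operators on $\mathbb Z^d$ with super-exponentially good approximations. His proof uses discriminants of finite Floquet matrices.
- Karpeshina, Parnovski and Shterenberg [KPS] obtain a half-line of absolutely continuous spectrum, for all $d\ge2$, for *quasi-periodic* trigonometric polynomials with almost every choice of frequencies.
- For $d=1$, the asymptotic velocity is known to exist under exponential rates [Y, GS].

Some rate is necessary, since multidimensional limit-periodic operators can have spectrum of measure zero [DFG].

### New results

For a unit vector $\mathbf e$ put $X=\mathbf e\cdot x$, $v=-2i\,\mathbf e\cdot\nabla$ and $\bar v_T=\frac1T\int_0^Te^{itH}ve^{-itH}dt$. If $f\in H^1$ and $|x|f\in L^2$, then
$$e^{itH}Xe^{-itH}f=Xf+t\,\bar v_tf.\tag{1.1}$$
This standard identity follows by truncating $X$ smoothly. Set
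$$s=\frac1{8d(d+1)!},\qquad A_d=\frac{4d+5}{s},\qquad\text{so that }A_2=1248.$$

**Theorem 1.** *Let $V\in L^\infty$ satisfy $(\mathrm P_A)$ with $A>2d$.*

*(a) The limit $Qf=\lim_{|T|\to\infty}\bar v_Tf$ exists for all $f\in H^1$ and lies in the absolutely continuous subspace $\mathcal H_{ac}$ of $H$.*

*(b) If also $\varepsilon_n\le C\exp(-p_n^A)$ for infinitely many $n$, then the spectrum of $H$ is purely absolutely continuous. If $\mathbf e$ is parallel to a vector of $\Gamma$, then $Qf\neq0$ for all nonzero $f\in H^1$.*

*(c) If $V\in C_b^\infty$ and $A\ge A_d$, then $\operatorname{dist}(e^{i\xi\cdot x}f,\mathcal H_{ac})\to0$ as $|\xi|\to\infty$, for every $f\in L^2$. In particular, the absolutely continuous spectrum is nonempty and unbounded.*

An *almost plane wave* with energy $E>0$ and momentum $\xi\in\mathbb R^d$ is a solution $\psi=e^{i\xi\cdot x}(1+u)$ of $H\psi=E\psi$ such that $u$ is a uniform limit of continuous $p_n\Gamma$-periodic functions and
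$$\|u\|_\infty\le E^{-1/8},\qquad \big||\xi|^2-E\big|\le E^{-1/8}.$$

**Theorem 2.** *Let $V\in C_b^\infty$ satisfy $(\mathrm E_{A_d})$ and be normalized to have mean zero. There is $E_*$ with the following properties.*

*(i) The spectrum of $H$ is purely absolutely continuous and contains $[E_*,\infty)$.*

*(ii) For every $E\ge E_*$ and all $\nu\in S^{d-1}$ outside a set of measure $O(E^{-1/8})$, there is an almost plane wave with energy $E$ and momentum $\varkappa\nu$, for a unique $\varkappa=\varkappa(E,\nu)>0$.*

*(iii) The set $\mathcal G$ of momenta of almost plane waves with $E\ge E_*$ fills a fraction $1-O(R^{-1/4})$ of the ball $|\xi|\le R$. The momentum determines the energy.*

Theorem 2 contains the four assertions of the main theorem of [KL]. To my knowledge it is new for every $d\ge3$, and Theorem 1 is new for every $d\ge2$. Part (b) needs no smoothness, smallness or high-energy assumption, and for $d=2$ it needs only $A>4$.

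I have not optimized the error exponents; some of those computed in [KL] for $d=2$ are better. I do not prove that the spectrum contains a half-line under a polynomial rate.

**Methods and credit.** The new mechanism is in §2. The classical $f$-sum rule gives a rate of convergence to the Asch–Knauf velocity [AK] that is polynomial in the period, with no separation of eigenvalues. A power rate then forces absolute continuity (compare [DMY, Open Question 9]).

Complex quasimomenta come from Thomas [T], and Cartan estimates are used in related ways in [Kr, KPS]. The geometry in §5 is a version of Bourgain's cluster lemma [B]. Monotonicity of resonant blocks appears in [P, KPS]. Carrying an estimate for all shifts through the induction in §6 is an idea of [KL].

## 2. Proof of Theorem 1(a)

Put $M=1+\|V\|_\infty$. Let $V_n$ be the average of $V$ over translations by $p_n\Gamma$. It is $p_n\Gamma$-periodic and has the same mean as $V$. Moreover $\|V-V_n\|_\infty\le2\varepsilon_n$ and $\|\partial^\alpha V_n\|_\infty\le\|\partial^\alpha V\|_\infty$.

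For real $W$ with $\|W\|_\infty\le M-1$, define $H_W$ and $\bar v_T^W$ as above. Then
$$\|vf\|,\ \|\bar v_T^Wf\|\le2\|(H_W+M)^{1/2}f\|.\tag{2.1}$$

Suppose $W$ is $p\Gamma$-periodic. Let $\Lambda=p^{-1}\Gamma^*$ be the dual lattice and $\mathcal B$ its fundamental parallelepiped. For $\xi\in\mathbb C^d$ define on $\ell^2(\Lambda)$
$$(H_W(\xi)u)(q)=(\xi+q)^2u(q)+\sum_{q'}\hat W(q-q')u(q'),\qquad \zeta^2:=\zeta\cdot\zeta .$$
Up to unitary equivalence this family is $\Lambda$-periodic. The map $f\mapsto f_k=(\hat f(k+q))_q$ identifies $H_W$ with $\int_{\mathcal B}^\oplus H_W(k)\,dk$, and $v$ acts as $\partial_{\mathbf e}H_W(k)$.

Let $\lambda_1(k)\le\lambda_2(k)\le\cdots$ be the eigenvalues. For $E\ge1$, at most $Cp^dE^{d/2}$ of them are $\le E$. Define $Q_W$ fiberwise as $\sum_\lambda P_\lambda vP_\lambda$, where $P_\lambda$ are the eigenprojections. It also obeys (2.1).

**Lemma 2.1.** *If $H_W(k)$ has at most $J$ eigenvalues $\le E$ for every $k$, then*
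$$\frac1{|\mathcal B|}\int_{\mathcal B}\big\|(\bar v_T^W(k)-Q_W(k))1_{H_W(k)\le E}\big\|_{HS}^2\,dk\le\frac{2J(J+1)}{|T|}.$$

*Proof.* Along a line $k+t\mathbf e$ there is an analytic orthonormal eigenbasis [Ka, Theorem VII.3.9]. Distinct eigenvalue branches meet only at countably many $t$. At any other $t$, order the basis $u_j$ and put $v_{jl}=\langle u_j,vu_l\rangle$. Differentiating the eigenvalue equation gives
$$Q_Wu_j=\lambda_j'u_j,\qquad\lambda_j''=2+2\sum_{l:\lambda_l\ne\lambda_j}\frac{|v_{jl}|^2}{\lambda_j-\lambda_l}.\tag{2.2}$$
Hence $S_m=\lambda_1+\dots+\lambda_m$ satisfies
$$2m-S_m''=2\sum_{j\le m<l,\ \lambda_l\ne\lambda_j}\frac{|v_{jl}|^2}{\lambda_l-\lambda_j}.$$

By the variational principle, $S_m(k+t\mathbf e)-mt^2$ is an infimum of affine functions, so it is concave. Thus the singular part of the second derivative of $S_m$ is nonpositive. Since $S_m$ is periodic, the pointwise derivative $S_m''$ has nonnegative mean over $\mathcal B$.

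Using $|(e^{ix}-1)/x|^2\le2/|x|$, the squared Hilbert–Schmidt norm is at most
$$\frac2{|T|}\sum_{j\le J}\sum_{l:\lambda_l\ne\lambda_j}\frac{|v_{jl}|^2}{|\lambda_l-\lambda_j|}\le\frac2{|T|}\sum_{m\le J}(2m-S_m'').$$
Now average over $k$. ∎

Write $Q_n=Q_{V_n}$. With $\Lambda$ and $\mathcal B$ corresponding to $p=p_n$, put
$$\|f\|_{(n)}=\|f\|_{H^2}+|\mathcal B|^{1/2}\operatorname*{ess\,sup}_k\|f_k\|_{\ell^2(\Lambda)} .$$
These norms are finite for Schwartz $f$. Splitting into cosets shows that they are nonincreasing in $n$.

Split $f$ at energy $E$. Lemma 2.1 and (2.1) bound $\|(\bar v_T^{V_n}-Q_n)f\|$ by
$$C\big[(p_n^{2d}E^d/|T|)^{1/2}+E^{-1/2}\big]\|f\|_{(n)}.$$
Choosing $E=(|T|/p_n^{2d})^{1/(d+1)}$, or using (2.1) if this number is less than 1, we get
$$\|(\bar v_T^{V_n}-Q_n)f\|\le C(p_n^{2d}/|T|)^{1/(2d+2)}\|f\|_{(n)}.\tag{2.3}$$

The vector $(e^{-itH}-e^{-itH_{V_n}})f$ has $L^2$ norm at most $2|t|\varepsilon_n\|f\|$ and $H^2$ norm at most $C\|f\|_{H^2}$. Interpolation gives
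$$\|(\bar v_T-\bar v_T^{V_n})f\|\le C(|T|\varepsilon_n)^{1/2}\|f\|_{H^2}.\tag{2.4}$$

Apply (2.3) and (2.4) for $n$ and $n+1$ with $T=p_{n+1}^d\varepsilon_n^{-1/2}$, or with $T\to\infty$ if $\varepsilon_n=0$. If $\|f\|_{(n)}<\infty$, it follows that $Qf:=\lim_m Q_mf$ exists and
$$\|(Q-Q_n)f\|\le C\sum_{m\ge n}(p_{m+1}^{2d}\varepsilon_m)^{\frac1{4d+4}}\|f\|_{(n)}\le C\min\Big(p_{n+1}^{-\frac{A-2d}{4d+4}},\ \varepsilon_n^c\Big)\|f\|_{(n)}\tag{2.5}$$
for some $c>0$.

Fix $a\in(2d,A)$ and, given $T$, choose $n$ with $p_n\le|T|^{1/a}<p_{n+1}$. Then (2.3)–(2.5) give, for some $c\in(0,1)$,
$$\|(\bar v_T-Q)f\|\le C_f|T|^{-c}.\tag{2.6}$$
By (2.1) and density, $\bar v_Tf$ converges for all $f\in H^1$. The limit $Q:H^1\to L^2$ is bounded and symmetric.

It remains to show that $Qf\in\mathcal H_{ac}$ for Schwartz $f$. Let $g$ be Schwartz and let $\mu=\langle g,1_{(\cdot)}(H)Qf\rangle$. With $w(t)=(\bar v_t-Q)f$, identity (1.1) gives
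$$\hat\mu(t)=\langle g,e^{-itH}Qf\rangle=\langle Xg,e^{-itH}f/t\rangle-\langle g,e^{-itH}Xf/t\rangle-\langle g,e^{-itH}w(t)\rangle .$$
Each term has the form $\langle g_1,e^{-itH}y(t)\rangle$, with $\|y(t)\|\le C|t|^{-c}$ and $\|y'(t)\|\le C/|t|$ for $|t|\ge1$.

Take a smooth partition $1=\chi_0(t)+\sum_{j\ge1}\chi(2^{-j}t)$, with $\chi_0$ compactly supported and $\chi$ supported in $\frac12\le|t|\le2$. Write
$$y_j(t)=\chi(2^{-j}t)y(t)=\int e^{it\tau}\check y_j(\tau)\,d\tau .$$
Plancherel's theorem and the Cauchy–Schwarz inequality give
$$\int\|\check y_j(\tau)\|\,d\tau\le C\big(\|y_j\|_{L^2}\|y_j'\|_{L^2}\big)^{1/2}\le C2^{-cj/2}.$$
By the spectral theorem,
$$\langle g_1,e^{-itH}y_j(t)\rangle=\int\langle g_1,e^{-it(H-\tau)}\check y_j(\tau)\rangle\,d\tau$$
is the Fourier transform of a measure of total variation at most $C2^{-cj/2}$. That measure is absolutely continuous, because its transform has compact support. So is the measure with transform $\chi_0\hat\mu$.

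Summing in total variation, $\mu$ is absolutely continuous. Since $g$ ranges over a dense set, $Qf\in\mathcal H_{ac}$. ∎

## 3. A Cartan estimate

Write $\mathcal R_W(\xi)=(H_W(\xi)-E)^{-1}$, with norm $\infty$ if the inverse does not exist. For a cube $I=x_0+[-r,r]^m$, let $\hat I$ and $2\hat I$ be the open polydiscs with center $x_0$ and radii $20r$ and $40r$.

**Lemma 3.1.** *Let $W$ be $p\Gamma$-periodic, $\Theta\ge3$, and $\|W\|_\infty,|E|\le\Theta^2$. Let $\zeta:\hat I\to\mathbb C^d$ be holomorphic with $|\zeta|\le\Theta$. Suppose $\|\mathcal R_W(\zeta(z^*))\|\le e^K$, where $K\ge\log\Theta$ and $|z^*-x_0|_\infty\le2r$. For $0<\delta<\frac12$ put*
$$K'=C(p\Theta)^dK\log^m(1/\delta),\qquad C=C(d,m,\Gamma).$$
*Then for all $x\in I$ outside a set of measure $\delta|I|$,*
$$\|\mathcal R_W(\zeta(z))\|\le e^{K'}\quad\text{for all complex $z$ with }|z-x|_\infty\le r\delta (K')^{-m-2}.$$

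*Proof.* Rescale to $I=[-1,1]^m$. The block of $H_W(\zeta)-E$ on $|q|>10\Theta$ has an inverse of norm at most $(77\Theta^2)^{-1}$. Its Schur complement $S(z)$ is a holomorphic matrix of size $J\le C(p\Theta)^d$ and norm at most $125\Theta^2$. Also $\|S^{-1}\|\le\|\mathcal R_W\|\le C(1+\|S^{-1}\|)$. Hence $\Phi=\det(S/125\Theta^2)$ satisfies
$$|\Phi|\le1,\qquad|\Phi(z^*)|\ge e^{-CJK},\qquad\|\mathcal R_W\|\le C/|\Phi|.$$

We use Cartan's estimate [L, §11.3] in the following form. If $\phi$ is holomorphic with $|\phi|\le1$ in $|z|<20$, and $|z_0|\le2$, then $\log|\phi(x)|\ge C\log(1/\delta)\log|\phi(z_0)|$ for $x\in[-1,1]$ outside a set of measure $\delta$. Apply this in one variable at a time. It gives $|\Phi(x)|\ge e^{-K_1}$ outside a set of measure $\delta|I|/2$, where $K_1=CJK\log^m(1/\delta)$.

A Taylor polynomial $P$ of degree $N\le CK_1$ in each variable is within $e^{-K_1}/10$ of $\Phi$ on $|z|_\infty\le2$. A one-variable polynomial $\phi$ of degree at most $N$ satisfies $|\phi'|\le t|\phi|$ at distance at least $N/t$ from its roots. So this inequality fails on a real set of measure at most $2N^2/t$.

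Apply this to every derivative of $P$, in every variable, with $t=2m(N+1)^{m+2}/\delta$. Outside a further set of measure $\delta|I|/2$ we get $|\partial^\alpha P(x)|\le t^{|\alpha|}|P(x)|$ for all $\alpha$. Taylor's formula gives $|P(z)-P(x)|\le|P(x)|/3$ for $|z-x|_\infty\le1/(4mt)$. There $|\Phi(z)|\ge e^{-K_1}/2$. ∎

## 4. Proof of Theorem 1(b)

Let $\mathbf e=\gamma/|\gamma|$ with $\gamma\in\Gamma\setminus0$.

**Lemma 4.1.** *Fix $E_0\ge1$ and $a>2d$. Let $W$ be real and $p\Gamma$-periodic with $\|W\|_\infty\le M-1$, and put $\sigma=\exp(-p^a)$. The set of $k\in\mathcal B$ for which some $j$ satisfies $\lambda_j(k)\le E_0$ and $|\partial_{\mathbf e}\lambda_j(k)|\le\sigma$ has measure $o(|\mathcal B|)$ as $p\to\infty$, uniformly in $W$.*

*Proof.* Put $r=p^{-2d-1}$ and $H(t)=H_W(k+t\mathbf e)$. By averaging over $k$, it suffices to show that the bad $t\in[0,r]$ have measure $o(r)$, uniformly in $k\in\mathcal B$.

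*Step 1: no eigenvalue is nearly constant.* We have $\mathbf e\cdot\Lambda\subset\frac{2\pi}{p|\gamma|}\mathbb Z$. Choose a bounded real $t_0$ with $|\mathbf e\cdot(k+q)+t_0|\ge\pi/(p|\gamma|)$ for all $q\in\Lambda$. At $t^*=t_0+iCp$, every $(k+t^*\mathbf e+q)^2$ has imaginary part of modulus at least $M$. So $\|(H(t^*)-E)^{-1}\|\le1$ for real $E$.

Apply Lemma 3.1 with $m=1$, with $|I|$ and $\Theta$ of order $p$, and with $\delta=\exp(-p^{c})$, where $c=(a-2d)/2$. Then $K'\le Cp^{2d+c}\log p<p^a$. For $-M\le E\le E_0+2$ we obtain
$$|\{t\in[0,r]:\operatorname{dist}(E,\operatorname{spec}H(t))\le\sigma\}|\le Cp\exp(-p^c).\tag{4.1}$$

*Step 2: polynomial approximation.* Choose $E_1\in[E_0+1,E_0+2]$ at distance at least $p^{-d}/C$ from $\operatorname{spec}H(0)$. On the circle with diameter $[-M,E_1]$, both $(H(0)-z)^{-1}$ and $v(H(0)-z)^{-1}$ are $O(p^d)$. The Riesz projection $P_t$ of $H(t)$ for this circle is therefore holomorphic for $|t|<4r$, and $\|P_t-P_0\|\le C/p$. The operator
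$$U_t=\big(P_tP_0+(1-P_t)(1-P_0)\big)\big(1-(P_t-P_0)^2\big)^{-1/2}$$
conjugates $P_0$ to $P_t$ and is unitary for real $t$.

Thus $\mathsf A(t)=U_t^{-1}H(t)U_t|_{\operatorname{Ran}P_0}$ is a holomorphic matrix of size $J\le Cp^d$ and norm $O(p^d)$. For real $t$ it is Hermitian, and its eigenvalues are those of $H(t)$ below $E_1$. A Taylor polynomial $\tilde{\mathsf A}$ of degree $N\le Cp^a$ has ordered eigenvalues satisfying $|\tilde\lambda_j-\lambda_j|\le\sigma^3$ on $[0,2r]$.

*Step 3: counting intervals.* Fix $j\le J$. All $\lambda_l'$ with $l\le J$ are bounded, and $S_l-lt^2$ is concave. So $\lambda_j'=S_j'-S_{j-1}'$ has variation at most $CJ$ on $[0,2r]$, and
$$\int_0^r\Big|\frac{\lambda_j(t+\sigma^2)-\lambda_j(t)}{\sigma^2}-\lambda_j'(t)\Big|dt\le CJ\sigma^2 .$$
Outside a set of measure $CJ\sigma$, the inequality $|\lambda_j'(t)|\le\sigma$ therefore implies that $t$ belongs to
$$Z=\{t\in[0,r]:|\tilde\lambda_j(t+\sigma^2)-\tilde\lambda_j(t)|<\theta\},$$
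for any $\theta\in(4\sigma^3,5\sigma^3)$. Choose $\theta$ so that neither polynomial
$$\det\big(\tilde{\mathsf A}(t+\sigma^2)\otimes1-1\otimes\tilde{\mathsf A}(t)\pm\theta\big)$$
vanishes identically. Then $Z$ consists of at most $2NJ^2+1$ intervals.

On each interval, moving in steps of length $\sigma^2$ shows that $\lambda_j$ oscillates by at most $7\sigma r+C\sigma^2\le\sigma$. By (4.1), each interval has length at most $Cp\exp(-p^c)$. Summing over the intervals and over $j$ gives $o(r)$. ∎

Now fix a Schwartz $f$, a number $E_0\ge1$, and $a\in(2d,A)$. With $\sigma_n=\exp(-p_n^a)$, define fiberwise
$$g_n=Q_n^{-1}1_{|Q_n|>\sigma_n}1_{H_{V_n}\le E_0}f .$$
Then $\|g_n\|_{(n)}\le C_{f,E_0}/\sigma_n$. By (2.5), $\|(Q-Q_n)g_n\|\to0$ along the subsequence in the hypothesis. By (2.2), Lemma 4.1 and $\|f\|_{(n)}\le\|f\|_{(0)}$,
$$\|f-Q_ng_n\|\le CE_0^{-1}\|f\|_{H^2}+o(1).$$
Letting $E_0\to\infty$ shows that $Q$ has dense range. Part (a) gives $\mathcal H_{ac}=L^2$. Since $Q$ is symmetric, it is also injective. ∎

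## 5. Resonant clusters and Theorem 1(c)

From now on $V\in C_b^\infty$ and $\rho$ is large. The notation $O(\rho^{-\infty})$ means $O(\rho^{-N})$ for every $N$, uniformly in the other parameters.

Take $n$ with $p=p_n\le\rho^s<p_{n+1}$, and let $W=V_n$. With $C_1$ a large constant, put
$$R_0=\rho^s,\qquad R_1=C_1\rho^{1/(4d)}/p\le C_1\rho^{1/8},\qquad L=2M+1.$$
Identify $\ell^2(\Lambda)$ with $\ell^2(k+\Lambda)$. For $Y\subset k+\Lambda$, let $H_Y$ be the compression of $H_W(k)$ to $\ell^2(Y)$.

**Lemma 5.1.** *Let $\rho^2/2\le E\le2\rho^2$ and $\mathcal S=\{\eta\in Y:||\eta|^2-E|\le L\}$. There are at most $\rho^{d+1}$ disjoint sets $\Omega_i\subset Y$, each meeting $\mathcal S$ and of diameter at most $R_1$, such that*
$$\|1_{Y\setminus\bigcup\Omega_i}u\|+\max_i\|[H_Y,1_{\Omega_i}]u\|\le C\|(H_Y-E')u\|+O(\rho^{-\infty})$$
*whenever $\|u\|=1$ and $|E'-E|\le1$.*

*Proof.* Join points of $\mathcal S$ at distance at most $r_1=3R_0$. Let the $\Omega_i$ be the $R_0$-neighborhoods in $Y$ of the connected components. Their number is at most $C(p\rho)^d\le\rho^{d+1}$.

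*Diameter.* Let $\mathcal C$ be a component with more than one point. For $\eta\in\mathcal C$, let $Z(\eta,r)$ be the span of the vectors $q=\eta'-\eta$ with $\eta'\in\mathcal C$ and $|q|\le r$. For $r\ge r_1$ these vectors satisfy $|\eta\cdot q|\le r^2$. Any $l$ independent vectors of $\Lambda$ span a volume at least $cp^{-l}$. So if $\dim Z(\eta,r)=l$, Cramer's rule shows that the projection of $\eta$ onto $Z(\eta,r)$ has length at most $C_0p^lr^{l+1}$.

Define $r_{l+1}=(2C_0+2)p^lr_l^{l+1}$. Let $l\le d$ be maximal such that $\dim Z(\eta,r_l)\ge l$ for all $\eta\in\mathcal C$. Then $Z=Z(\eta,r_{l+1})$ has dimension $l$ for some $\eta$.

If $\eta'\in\mathcal C$ and $|\eta'-\eta|\le r_{l+1}-r_l$, then $Z(\eta',r_l)$ is contained in $Z$, hence equals $Z$. Since $\eta'-\eta\in Z$, we get
$$|\eta'-\eta|\le2C_0p^lr_l^{l+1}\le r_{l+1}-r_l-r_1 .$$
A chain in $\mathcal C$ with steps at most $r_1$ cannot leave this ball. So $\operatorname{diam}\mathcal C\le2r_{d+1}$. Finally, $pr_{d+1}\le C(pr_1)^{(d+1)!}\le C\rho^{1/(4d)}$.

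*The estimate.* Approximating $W$ uniformly by band-limited functions gives $\|1_{Y_1}W1_{Y_2}\|\le C_N\operatorname{dist}(Y_1,Y_2)^{-N}$. Let $\pi_r$ be the indicator of $\{\operatorname{dist}(\cdot,\mathcal S)>r\}$, and put $\epsilon=\|(H_Y-E')u\|$. For $r\ge0$,
$$2M\|\pi_{r+\sqrt{R_0}}\,u\|\le\epsilon+M\|\pi_ru\|+O(\rho^{-\infty}).\tag{5.1}$$
Iterating gives $\|\pi_{R_0/2}u\|\le C\epsilon+O(\rho^{-\infty})$.

A point within $R_0/2$ of $\mathcal S$ is at distance at least $R_0/2$ from $\Omega_i$ or from $Y\setminus\Omega_i$. Hence $[W,1_{\Omega_i}](1-\pi_{R_0/2})=O(\rho^{-\infty})$, which completes the proof. ∎

**Proof of Theorem 1(c).** By density we may assume that $f$ is Schwartz. Put $f_\xi=e^{i\xi\cdot x}f$, $\rho=|\xi|$ and $\mathbf e=\xi/\rho$. The constants in §2 are uniform in $\mathbf e$, and $\|f_\xi\|_{(n)}\le C\rho^2$.

Use Lemma 5.1 with $Y=k+\Lambda$. Choose $\eta_i\in\Omega_i$ and put $\tilde v=\sum_i2(\mathbf e\cdot\eta_i)1_{\Omega_i}$. Let $P$ be the spectral projection of $H_W(k)$ for $[E-1,E+1)$. Its rank is at most $\rho^{d+1}$. Apply the lemma to each eigenvector in its range, using $\|v1_{Y_1}u\|^2\le\|1_{Y_1}u\|\,\|v^2u\|$. This gives
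$$\|(v-\tilde v)P\|\le CR_1,\qquad\|[H_W(k),\tilde v]P\|=O(\rho^{-\infty}).$$
Hence $\|(\bar v_T^W-v)P\|\le CR_1$ for $T=\rho^N$, with any fixed $N$.

Cover $\{\lambda:|\lambda-\rho^2|\le\rho^{5/4}\}$ by $O(\rho^{5/4})$ disjoint windows of this kind. By Cauchy–Schwarz they contribute at most $CR_1\rho^{5/8}\le C\rho^{3/4}$ to $\|(\bar v_T^W-v)f_\xi\|$. Since $\|(H_W-\rho^2)f_\xi\|\le C\rho$, the remaining energies contribute $O(\rho^{3/4})$ by (2.1).

For large $N$, (2.3) gives $\|(\bar v_T^W-Q_n)f_\xi\|\le1$. Since $s(A-2d)>4d+4$, (2.5) gives $\|(Q-Q_n)f_\xi\|=o(\rho)$. Finally $vf_\xi=2\rho f_\xi+O(1)$. Thus $f_\xi=(2\rho)^{-1}Qf_\xi+o(1)$, and (a) applies. ∎

## 6. Proof of Theorem 2

Fix $E=\rho^2$ and put $m=d-1$. For $j\ge0$ let
$$\rho_j=\rho^{2^j},\qquad K_j=\rho_j^{d+1},\qquad\text{so that }K_{j+1}=K_j^2 .$$
Let $W_j=V_n$ and $\Lambda_j=p_n^{-1}\Gamma^*$, where $p_n\le\rho_j^s<p_{n+1}$. Then $\hat W_j(0)=0$, and $(\mathrm E_{A_d})$ gives
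$$\|V-W_j\|_\infty\le C\exp(-\rho_jK_j^4).\tag{6.1}$$
Put $\beta_j(b)=\min(\frac13,\operatorname{dist}(b,\Lambda_j))$.

Let $\mathcal R_W'(\xi)$ be the inverse of the compression of $H_W(\xi)-E$ to $\ell^2(\Lambda\setminus0)$. When it exists, set
$$u_W(\xi)=\delta_0-\mathcal R_W'(\xi)\hat W,\qquad F_W(\xi)=\xi^2-E+(Wu_W(\xi))(0).$$
Then $(H_W(\xi)-E)u_W=F_W\delta_0$, and $F_W$ is real for real $\xi$. We construct zeros of $F_{W_j}$ inductively.

We use the following stability property.

**(S)** Let $|\xi|\le2\rho$, and let $\mathcal R$ be $\mathcal R_W(\xi)$ or $\mathcal R'_W(\xi)$, with $\|\mathcal R\|\le B$ and $B\ge1$. If $\xi$ and $W$ change by at most $\tau\le\rho^{-3}/B$, the inverse persists. It has norm at most $2B$ and changes by at most $C\rho^2B^2\tau$.

This follows from $\|(1+|q|^2)\mathcal R\|\le C\rho^2B$ and a Neumann series.

### 6.1. The first scale

Here $W=W_0$ and $\Lambda=\Lambda_0$, as in §5. Let $h(\eta)$ be the compression of $H_W(\eta)$ to $\{|q|\le R_1\}$. Its size is $O(\rho^{1/4})$.

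Call a point $\xi^\circ$ with $|\xi^\circ|=\rho$ *nonresonant* if $|\xi^\circ\cdot q|\ge4\rho^{1/2}|q|$ for all $q\in\Lambda$ with $|q|\le R_1$. The other points form a fraction $O(\rho^{-1/4})$ of the sphere. Fix a nonresonant point and choose coordinates with $\xi^\circ=(0,\dots,0,\rho)$.

For complex $\eta$ within $\rho^{1/2}$ of $\pm\xi^\circ$,
$$|(\eta+q)^2-\eta^2|\ge\rho^{2/5}\qquad(q\in\Lambda,\ 0<|q|\le R_1).\tag{6.2}$$
So $h(\eta)$ has exactly one eigenvalue $\eta^2+g(\eta)$ within $\rho^{2/5}/2$ of $\eta^2$. The function $g$ is holomorphic, and the Schur complement formula gives $g=O(\rho^{-2/5})$. On the balls of half the radius, its first and second derivatives are $O(\rho^{-1/2})$.

For $z\in\mathbb C^m$ with $|z|_\infty<3$, put $\nu(z)=\rho^{-1}(z,\sqrt{\rho^2-z^2})$. The equation $\varkappa^2+g(\varkappa\nu(z))=E$ has a holomorphic solution $\varkappa_*(z)=\rho+O(\rho^{-7/5})$, real for real $z$. Put $\xi_*=\varkappa_*\nu$ and $I_*=[-1,1]^m$.

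**Lemma 6.1.** *Let $b\in\mathbb R^d\setminus0$ and $0<\epsilon<1$. The set of $x\in I_*$ for which $\eta=\xi_*(x)+b$ satisfies $||\eta|^2-E|\le L$ and $\operatorname{dist}(E,\operatorname{spec}h(\eta))\le\epsilon$ has measure at most $C\rho\,(\epsilon/\min(1,|b|))^{1/2}$.*

*Proof.* We may assume that $\epsilon<|b|$ and that the set is nonempty. Then $|\xi^\circ+b|=\rho+O(1)$. Write $b=(b',b_d)$.

Suppose $|b'|\ge\rho^{1/4}$, and choose $i\le m$ with $|b_i|\ge c\rho^{1/4}$. The $x_i$-derivative of $h(\xi_*(x)+b)$ is $2b_i+O(R_1)$. So every ordered eigenvalue is monotone in $x_i$ with speed at least 1, and the measure is $O(\rho^{1/4}\epsilon)$.

Otherwise $b_d=O(1)$ or $b_d=-2\rho+O(1)$, and $\eta$ is within $2\rho^{1/4}$ of $\pm\xi^\circ$. Our set is then contained in $\{|\phi|\le\epsilon\}$, where
$$\phi=2\xi_*\cdot b+b^2+g(\xi_*+b)-g(\xi_*).$$
If $b_d=-2\rho+O(1)$, then $\partial_1^2\phi=4+o(1)$, and the measure is $O(\epsilon^{1/2})$.

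If $b_d=O(1)$, then on $|z|_\infty<3$
$$\phi=2\rho b_d+2z\cdot b'+b^2+O(\rho^{-1/2}|b|).$$
When $|b_d|\ge|b'|$, we have $|\phi|\ge|b|>\epsilon$. When $|b_d|<|b'|$, some $|\partial_i\phi|$ is at least $c|b|$ throughout $I_*$, and the measure is $O(\epsilon/|b|)$. ∎

It follows that for each fixed $N>d$, all large $\rho$ and all real $b\notin\Lambda$,
$$|\{x\in I_*:\|\mathcal R_W(\xi_*(x)+b)\|>\rho^N\}|\le\rho^{2d+2-N/2}\beta_0(b)^{-1/2},\tag{6.3}$$
$$|\{x\in I_*:\|\mathcal R'_W(\xi_*(x))\|>\rho^N\}|\le\rho^{2d+3-N/2}.\tag{6.4}$$

To see (6.3), take a unit eigenvector $u$ with eigenvalue within $\rho^{-N}$ of $E$. By Lemma 5.1, some $1_{\Omega_i}u$ has norm at least $\frac12\rho^{-(d+1)/2}$ and satisfies $\|(H_Y-E)1_{\Omega_i}u\|\le C\rho^{-N}$. It is supported within $R_1$ of a point $\eta\in\mathcal S$, so $\operatorname{dist}(E,\operatorname{spec}h(\eta))\le\rho^{d-N}$. Now sum Lemma 6.1 over the at most $\rho^{d+1}$ relevant points of $b+\Lambda$.

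For (6.4), use $Y=\xi_*+(\Lambda\setminus0)$. By (6.2), every $\eta\in\mathcal S$ is farther than $R_1$ from the deleted point, so the same argument applies. Nonzero vectors of $\Lambda$ have length at least $1/\rho$.

### 6.2. Charts

Let $F$ and $\varkappa$ be holomorphic and real at real points. Put $\xi(z)=\varkappa(z)\nu(z)$ and
$$G(z)=(\partial_1F,\dots,\partial_mF,\rho^{-1}\partial_dF)(\xi(z))-2(z,1).$$
Call $(F,\varkappa)$ *$\omega$-regular* on a set if, on that set,
$$F(\xi(z))=0,\qquad|\varkappa-\rho|+|G|+|\nabla_zG|\le\omega .$$

A *$(B,\omega)$-chart for $W$* is a cube $I\subset I_*$ of half-side $r\ge1/B$, together with a function $\varkappa$, such that on $\hat I$ we have $\|\mathcal R_W'(\xi(z))\|\le B$ and $(F_W,\varkappa)$ is $\omega$-regular. We always assume $B\ge\rho^4$, $\omega\le\rho^{-1/4}$ and $r<1/40$.

**Lemma 6.2 (small shifts).** *In a $(B,\omega)$-chart, for each real $b$ with $0<|b|\le B^{-8}$ there is $x\in I$ with $\|\mathcal R_W(\xi(x)+b)\|\le|b|^{-2}$.*

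*Proof.* With $\tilde b=(b',\rho b_d)$,
$$b\cdot\nabla F_W(\xi(x))=2(x\cdot b'+\rho b_d)+\tilde b\cdot G(x).$$
If $|\rho b_d|\ge2d|b'|$, this has modulus at least $c|\tilde b|$. Otherwise its derivative in the direction $b'$ is at least $c|\tilde b|$. In both cases its modulus is at least $c|b|/B$ at some $x\in I$.

By (S), $F_W$ is holomorphic and $O(B)$ within $B^{-2}$ of $\xi(x)$. The Taylor remainder is thus $O(B^5|b|^2)$, so $|F_W(\xi(x)+b)|\ge c|b|/B$. The Schur complement formula gives
$$\|\mathcal R_W(\xi(x)+b)\|\le CB^3/|b|\le|b|^{-2}.\qquad∎$$

**Lemma 6.3 (moving the zero set).** *Let $I\subset I_*$ have half-side at least $1/B$, and let $(F,\varkappa)$ be $\omega$-regular on $2\hat I$. Suppose $F$ and $\tilde F$ are holomorphic on the $B^{-2}$-neighborhood of $\xi(2\hat I)$ and real at real points. Suppose that there $|F|\le CB$ and $|\tilde F-F|\le\tau\le B^{-20}$. Then there is $\tilde\varkappa$ with $|\tilde\varkappa-\varkappa|\le\tau$ such that $(\tilde F,\tilde\varkappa)$ is $(\omega+B^7\tau)$-regular on $\hat I$.*

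*Proof.* Regularity gives $\nu\cdot\nabla F=2\rho(1+o(1))$ at $\xi(z)$. Second derivatives of $F$ are $O(B^5)$ nearby. By Rouché's theorem, $t\mapsto\tilde F(t\nu(z))$ has exactly one zero $\tilde\varkappa(z)$ in $|t-\varkappa(z)|<\tau$. This zero is holomorphic in $z$, and real for real $z$ by uniqueness.

The function $G$ changes by $O(B^5\tau)$ on $2\hat I$. By Cauchy's estimate, its gradient changes by $O(B^6\tau)$ on $\hat I$. ∎

Put $\omega_j=(1-2^{-j-1})\rho^{-1/4}$. A *chart of level $j$* is an $(e^{K_j},\omega_j)$-chart for $W_j$ with the following property:
$$\text{for every }b\in\mathbb R^d\setminus\Lambda_j\text{ there is }x\in I\text{ with }\ \|\mathcal R_{W_j}(\xi(x)+b)\|\le\beta_j(b)^{-K_j}.\tag{6.5}$$
By periodicity it suffices to consider $b$ with $|b|=\operatorname{dist}(b,\Lambda_j)$. Such $b$ are bounded.

### 6.3. Level 0

Let $W=W_0$, $N_0=4d+8$ and $B=\rho^{N_0+5}$. Divide $I_*$ into cubes of half-side $1/\lceil\rho^{N_0+4}\rceil$. Keep those containing a point $x$ with $\|\mathcal R'_W(\xi_*(x))\|\le\rho^{N_0}$. By (6.4), the discarded measure is at most $1/\rho$. For a kept cube $I$, (S) gives $\|\mathcal R_W'\|\le2\rho^{N_0}$ on the $B^{-2}$-neighborhood $\mathcal U$ of $\xi_*(2\hat I)$.

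Define $u_*$ and $F_*$ like $u_W$ and $F_W$, with $h(\xi)$ in place of $H_W(\xi)$. By (6.2), the inverse involved is $O(\rho^{-2/5})$, both on $\mathcal U$ and at $\xi_*(z)$ for all $|z|_\infty<3$. We have $F_*(\xi_*)=0$, and differentiation gives
$$\partial_iF_*=2\xi_i+O\big(\rho^{-4/5}(|\xi_i|+R_1)\big).$$
With Cauchy's estimate, this shows that $(F_*,\varkappa_*)$ is $O(\rho^{-1/2})$-regular on $|z|_\infty<2$.

The iteration (5.1), with $\mathcal S$ replaced by $\{q=0\}$, gives $\|1_{|q|>R_0/2}u_*\|=O(\rho^{-\infty})$. So $(H_W(\xi)-E)u_*=F_*\delta_0+O(\rho^{-\infty})$. Applying $\mathcal R_W'$ yields, on $\mathcal U$,
$$\|u_W-u_*\|+|F_W-F_*|=O(\rho^{-\infty}).\tag{6.6}$$
Lemma 6.3 now gives a $(B,\omega_0)$-chart with $\varkappa=\varkappa_*+O(\rho^{-\infty})$.

For $|b|\le B^{-8}$, (6.5) follows from Lemma 6.2. Otherwise choose $N=N(d)$ so large that the right side of (6.3) is less than $|I|$. Then (S) gives $x\in I$ with $\|\mathcal R_W(\xi(x)+b)\|\le2\rho^N\le3^{K_0}$. Thus every kept cube carries a chart of level 0.

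### 6.4. The inductive step

Let $(I,\varkappa)$ be a chart of level $j$. Write
$$W=W_j,\quad\tilde W=W_{j+1},\quad K=K_j,\quad B=e^{K^2},\quad\tau_j=\exp(-\rho_jK^4/2).$$
There are at most $\rho_j$ cosets in $\Lambda_{j+1}/\Lambda_j$. Choose bounded representatives $\theta$, including $0$. The nonzero ones satisfy $\beta_j(\theta)\ge1/\rho_j$. On $\ell^2(\Lambda_{j+1})$, the operator with potential $W$ is $\bigoplus_\theta H_W(\xi+\theta)$.

Suppose $b$ is bounded and $\beta_j(b)\ge\beta>0$. By (6.5), Lemma 3.1 applies to $\zeta=\xi+b$ with $\Theta=2\rho$. For $\delta\ge\rho_j^{-C(d)}$ it gives
$$K'\le C(\rho_j^s\rho)^dK\log(1/\beta)\log^m\rho_j\le\rho_j^{-1/2}K^2\log(1/\beta).\tag{6.7}$$

*The new charts.* Use this for $b=\theta\ne0$, with $\beta=1/\rho_j$ and $\delta=\rho_j^{-2}$. Then $K'\le K^2/2$. Divide $I$ into $\ell^m$ equal cubes, where $\ell=\lceil\rho_j^{3+2(d+1)^2}\rceil$. Their half-side exceeds $1/B$. Keep the cubes $\tilde I$ that contain a point outside all the exceptional sets. The discarded measure is at most $|I|/\rho_j$.

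By the choice of $\ell$, the conclusion of Lemma 3.1 holds on the doubled polydisc of each kept cube. There $\mathcal R_W'(\xi(z))$, computed on $\Lambda_{j+1}\setminus0$, has norm at most $B^{1/2}$. On the $B^{-2}$-neighborhood of these points $\xi(z)$, (S) and (6.1) give
$$\|\mathcal R_W'\|,\ \|\mathcal R'_{\tilde W}\|\le B,\qquad|F_{\tilde W}-F_W|+\|u_{\tilde W}-u_W\|\le\tau_j .$$
Lemma 6.3 produces a $(B,\omega_{j+1})$-chart $(\tilde I,\tilde\varkappa)$ for $\tilde W$. With $\tilde\xi=\tilde\varkappa\nu$, another use of (S) gives
$$|\tilde\varkappa-\varkappa|\le\tau_j,\qquad\|u_{\tilde W}(\tilde\xi)-u_W(\xi)\|\le\tau_j^{1/2}.\tag{6.8}$$

*Property (6.5).* Let $|b|=\operatorname{dist}(b,\Lambda_{j+1})>0$. If $|b|\le B^{-8}$, use Lemma 6.2.

Otherwise put $\beta=\beta_{j+1}(b)\ge B^{-8}$, so that $\beta_j(b+\theta)\ge\beta$ for every $\theta$. Apply (6.7) to all the shifts $b+\theta$, with $\delta=\ell^{-m}/(2\rho_j)$. The exceptional sets have total measure at most $|\tilde I|/2$. So at some $x\in\tilde I$,
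$$\max_\theta\|\mathcal R_W(\xi(x)+b+\theta)\|\le\beta^{-K^2/2}\le e^{4K^4}.$$
Since $\tau_j\le\rho^{-3}e^{-4K^4}$, (S) gives
$$\|\mathcal R_{\tilde W}(\tilde\xi(x)+b)\|\le2\beta^{-K^2/2}\le\beta^{-K_{j+1}}.$$
Thus the new charts have level $j+1$. All largeness conditions on $\rho$ are independent of $j$.

### 6.5. The limit

Outside a set of measure $O(\sum_j\rho_j^{-1})=O(1/\rho)$, each $x\in I_*$ lies in a nested sequence of charts of all levels. Let $\xi_j$ be the corresponding momenta and put $u_j=u_{W_j}(\xi_j)$. Then $(H_{W_j}(\xi_j)-E)u_j=0$. By (6.8), $\xi_j\to\xi=\varkappa\nu(x)$, with $\varkappa^2=E+O(\rho^{-2/5})$.

The derivatives of $W_j$ are bounded uniformly in $j$. The eigenvalue equation therefore gives $\|\langle q\rangle^{2d}u_j\|\le\rho^C$. On $p^{-1}\Gamma^*$,
$$\|w\|_{\ell^1}\le Cp^{d/2}\|w\|^{1/2}\|\langle q\rangle^{2d}w\|^{1/2}.$$
Together with (6.6) and (6.8), this yields
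$$\|u_0-u_*(\xi_0)\|_{\ell^1}+\sum_j\|u_{j+1}-u_j\|_{\ell^1}=O(\rho^{-\infty}).$$
Also $\|u_*-\delta_0\|_{\ell^1}\le C\rho^{1/8-2/5}=o(\rho^{-1/4})$. The periodic functions with Fourier coefficients $u_j$ thus converge uniformly to a function $1+u$ with $\|u\|_\infty\le\rho^{-1/4}$. Passing to the limit in distributions gives an almost plane wave with energy $E$ and momentum $\xi$.

Cutting this wave off on large balls gives a Weyl sequence, so $E\in\operatorname{spec}H$. With Theorem 1(b), this proves (i).

The nonresonant points are covered by $O(\rho^{d-1})$ patches $\rho\nu(I_*)$ with nonresonant centers. In each patch we lost area $O(1/\rho)$. The exceptional directions therefore have measure $O(\rho^{-1/4})$, which proves existence in (ii).

For uniqueness and (iii), take two almost plane waves with momenta $\varkappa\nu$, $\varkappa'\nu$ and energies $E,E'\in[\rho^2,4\rho^2]$. By elliptic regularity, $U=1+u$ and $U'=1+u'$ are almost periodic together with all their derivatives. Use the mean-value inner product and put $D=-i\nabla$. The equations give $\|DU'\|\le C\rho$ and
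$$(E'-E)\langle U,U'\rangle=(\varkappa'^2-\varkappa^2)\langle U,U'\rangle+2(\varkappa'-\varkappa)\langle u,\nu\cdot DU'\rangle .$$
Consequently
$$E'-E=(\varkappa'^2-\varkappa^2)\big(1+O(\rho^{-1/4})\big).$$
This proves both uniqueness claims. It also shows that, for fixed $\nu$, the map $E^{d/2}\mapsto\varkappa^d$ is bi-Lipschitz with constants $1+O(\rho^{-1/4})$ where it is defined.

The triples $(\xi,E,u)$ defining almost plane waves with $E\ge E_*$ form a closed subset of a separable Banach space. So $\mathcal G$ and the set of admissible pairs $(E,\nu)$ are analytic sets, hence Lebesgue measurable. By (ii) and Fubini's theorem, $\mathcal G$ fills a fraction $1-O(\rho^{-1/4})$ of the shell $\rho\le|\xi|\le2\rho$. Summing over dyadic shells proves (iii). ∎

## References

- [AK] J. Asch, A. Knauf, *Motion in periodic potentials*, Nonlinearity 11 (1998).
- [B] J. Bourgain, *On growth of Sobolev norms in linear Schrödinger equations with smooth time dependent potential*, J. Anal. Math. 77 (1999).
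- [DFG] D. Damanik, J. Fillman, A. Gorodetski, *Multidimensional almost-periodic Schrödinger operators with Cantor spectrum*, arXiv:1809.02720.
- [DMY] D. Damanik, T. Malinovitch, G. Young, *What is ballistic transport?*, arXiv:2403.19618.
- [GS] M. Gomez Solis, *Two-scale band geometry and ballistic transport for limit-periodic Schrödinger operators*, arXiv:2611.01303.
- [Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer.
- [KL] Yu. Karpeshina, Y.-R. Lee, *Spectral properties of a limit-periodic Schrödinger operator in dimension two*, arXiv:1008.4632.
- [KLSS] Yu. Karpeshina, Y.-R. Lee, R. Shterenberg, G. Stolz, *Ballistic transport for the Schrödinger operator with limit-periodic or quasi-periodic potential in dimension two*, Comm. Math. Phys. 354 (2017).
- [KPS] Yu. Karpeshina, L. Parnovski, R. Shterenberg, *Bethe–Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schrödinger operators*, Ann. of Math. 203 (2026).
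- [Kr] H. Krüger, *Absolutely continuous spectrum for limit-periodic Schrödinger operators*, arXiv:1304.2805.
- [L] B. Ya. Levin, *Lectures on Entire Functions*, AMS, 1996.
- [P] L. Parnovski, *Bethe–Sommerfeld conjecture*, Ann. Henri Poincaré 9 (2008).
- [SS] M. Skriganov, A. Sobolev, *On the spectrum of polyharmonic operators with limit-periodic potentials*, St. Petersburg Math. J. 17 (2006).
- [T] L. Thomas, *Time dependent approach to scattering from impurities in a crystal*, Comm. Math. Phys. 33 (1973).
- [Y] G. Young, *Ballistic transport for limit-periodic Schrödinger operators in one dimension*, J. Spectr. Theory 13 (2023).
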